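# Boundaries of Varieties in Kähler Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a local-to-global principle for boundaries of holomorphic chains in compact Kähler manifolds. It implies that a compact, oriented, real analytic, maximally complex submanifold of dimension at least three bounds whenever its first Betti number is zero. For connected real analytic boundaries of arbitrary topology we give a linear moment condition which is necessary and sufficient.

**Table of Contents**

1. Introduction
2. Statement of the Problem
3. Discussion of the Main Results
4. The Manifold of Germs
5. The Basic Inequality
6. The One-Form Dual to a Boundary
7. From Local to Global
8. Local Solutions
9. A Linear Moment Condition
10. A Boundary without Local Solutions
11. The Relation to Earlier Work

## §1. Introduction.

The complex Plateau problem asks which compact oriented submanifolds $M$ of dimension $2p-1$ in a complex manifold $X$ are boundaries of holomorphic $p$-chains. Such an $M$ must be **maximally complex**: each of its tangent spaces must contain a complex subspace of dimension $p-1$. Throughout this paper $p\ge2$.

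Harvey and Lawson proved that this pointwise condition is also sufficient when $X$ is Stein [HL₁], and when $X=\mathbb P^n-\mathbb P^{n-k}$ with $k<p$ [HL₂]. In $\mathbb P^n$ itself it is insufficient for every $p$. They give two families of counterexamples in [HL₃], which we recall in §2.

Several criteria for bounding in $\mathbb P^n$ are known. Dolbeault and Henkin [DH] use solutions of the shock wave equation, and their work was extended by Dinh [Di] and Sarkis [S]. Harvey and Lawson use an infinite system of non-linear moment conditions [HL₃] and, under further hypotheses, linking numbers [HL₄]. These criteria do not say when maximal complexity is enough by itself, as it is in $\mathbb C^n$. For example, it does not seem to have been known whether every real analytic, maximally complex 3-sphere in $\mathbb P^n$ bounds.

We show that the global obstruction disappears as soon as one cohomology class vanishes.

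**The Main Result.** *Let $M$ be a compact, oriented, maximally complex submanifold of dimension $2p-1\ge3$ in a compact Kähler manifold $(X,\omega)$. Suppose that $\omega^{p-1}$ is exact on $M$, which is automatic if $b_1(M)=0$. Then $M$ bounds a holomorphic $p$-chain if and only if it does so locally. Local solutions always exist if $M$ is real analytic, or if $M$ is of class $C^2$ and globally minimal.*

There is no restriction on the codimension of $M$ or the signature of its Levi form, and $X$ need not be algebraic. The class of $\omega^{p-1}$ vanishes in both of the classical cases above, and it is non-zero in both families of counterexamples.

For connected real analytic $M$ we also remove the topological hypothesis. Such an $M$ bounds if and only if $\int_M\theta\wedge\omega^{p-1}=0$ for every closed holomorphic 1-form $\theta$, without poles, on its maximal analytic continuation.

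The proofs use neither Cauchy transforms nor a global projection. We work on the manifold of all germs of $p$-dimensional complex submanifolds of $X$, where the problem becomes a linear equation $df=\eta$. By Oka's theorem this manifold is pseudoconvex in a weak sense, and that suffices to solve the equation in $L^2$. Precise statements are in §3, and the proofs occupy §§4–10.

## §2. Statement of the Problem.

From now on $(X,\omega)$ is a Kähler manifold of dimension $n$ which is compact or, more generally, has a continuous plurisubharmonic exhaustion function $\varrho$. We fix a compact oriented $C^1$ submanifold $M\subset X$ of dimension $2p-1\ge3$, not necessarily connected. For currents we write $dT(\varphi)=T(d\varphi)$. A **holomorphic $p$-chain** is a locally finite integer combination of irreducible $p$-dimensional subvarieties.

**Definition 2.1.** We say that $M$ **bounds** if there is a holomorphic $p$-chain $T$ in $X-M$, with finite mass and relatively compact support in $X$, such that $dT=M$. We say that $M$ **bounds locally** if each point of $M$ has a neighborhood $B$ with a holomorphic $p$-chain $T_B$ of finite mass in $B-M$ such that $dT_B=M$ in $B$.

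A submanifold which bounds also bounds locally, and one which bounds locally is maximally complex.

**Main Problem.** When can these implications be reversed?

We use the following structure theorem. It is due to King [K] for positive currents, to Harvey and Shiffman [HS] under a hypothesis on the support, and to Alexander [A] in general.

**Theorem 2.2.** *A $d$-closed, locally rectifiable current of bidimension $(p,p)$ on a complex manifold is a holomorphic $p$-chain.*

**The Known Obstructions.** The next two examples are from [HL₃, §2]. In each of them $M$ can be taken real analytic, and $M$ does not bound.

**Example 2.3.** Let $M$ be a real hypersurface in a $p$-dimensional projective manifold $V\subset\mathbb P^n$ which is not homologous to zero in $V$. By the hard Lefschetz theorem, some closed 1-form $\beta$ on $V$ satisfies $\int_M\beta\wedge\omega^{p-1}\neq0$.

**Example 2.4.** Let $Y$ be a projective manifold of dimension $p-1$, and let $C$ be the curve $w=\exp(z+1/z)$. Let $M\subset Y\times C\subset\mathbb P^n$ be a hypersurface homologous to $Y\times\{|z|=1\}$. Here $\int_M (dz/z)\wedge\omega^{p-1}\neq0$.

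In both cases, then, $\omega^{p-1}$ is not exact on $M$.

**Note 2.5.** The Kähler hypothesis is essential. The image of the unit sphere in the Hopf surface $(\mathbb C^2-0)/(z\sim2z)$ is real analytic and simply connected, but it is not homologous to zero.

## §3. Discussion of the Main Results.

**Theorem 3.1. (The Local-to-Global Principle.)** *Suppose that $[\omega]^{p-1}=0$ in $H^{2p-2}(M;\mathbb R)$. If $M$ bounds locally, then $M$ bounds.*

Call $M$ **globally minimal** if no non-empty compact subset of $M$ is a union of locally closed complex submanifolds of dimension $p-1$. This holds, for instance, when $M$ contains no such submanifold at all. In §8 we check that real analytic and globally minimal boundaries have local solutions. Since $H^{2p-2}(M;\mathbb R)\cong H_1(M;\mathbb R)$, we obtain the following.

**Corollary 3.2.** *Let $M$ be maximally complex, and either real analytic, or of class $C^2$ and globally minimal. If $\omega^{p-1}$ is exact on $M$, and in particular if $b_1(M)=0$, then $M$ bounds.*

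In projective space the hypothesis has a simple meaning. The class of $\omega^{p-1}$ on $M$ is proportional to the Poincaré dual of the real curve cut out by a generic linear subspace of codimension $p-1$. The theorem of [HL₂] quoted in §1 applies when some such curve is empty. We need much less.

**Corollary 3.3.** *Let $M\subset\mathbb P^n$ be maximally complex, with either regularity hypothesis of Corollary 3.2. If the curve $M\cap\mathbb P^{n-p+1}$ is zero in $H_1(M;\mathbb Q)$, then $M$ bounds. In particular, $M$ bounds if it misses some algebraic subvariety of codimension $p-1$.*

Now let $M$ be connected, real analytic and maximally complex. It is a real hypersurface in a unique germ of $p$-dimensional complex manifold. Continue this germ along all paths in $X$ for as long as it stays non-singular. The result is a connected complex manifold $N\supset M$ immersed in $X$, the **maximal continuation** of $M$. Call a form on $N$ **tame** if it is square integrable on every compact piece of a subvariety, even where that subvariety is singular. Exact definitions are given in §4.

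**Theorem 3.4. (The Moment Condition.)** *Let $X$ be compact, and let $M$ be connected, real analytic and maximally complex. Then $M$ bounds if and only if*
$$\int_M\theta\wedge\omega^{p-1}=0\quad\text{for every tame closed holomorphic 1-form }\theta\text{ on }N.\tag{3.1}$$
*If $M$ does not bound, then (3.1) fails for a form which equals $\partial h$ near $M$, where $h$ is a real pluriharmonic function.*

Thus the kind of integral which appears in Examples 2.3 and 2.4 accounts for every connected real analytic counterexample. Finally, the local hypothesis in Theorem 3.1 cannot be weakened to maximal complexity.

**Theorem 3.5.** *For each integer $k\ge1$ there is a projective threefold containing a compact, oriented, maximally complex 3-manifold of class $C^k$ which does not bound, although every Kähler form is exact on it.*

Here is the idea of the proof of Theorem 3.1. The differences of the local solutions form a cocycle, which we represent by a closed 1-form $\eta$ on the manifold of germs. If $\eta=df$ with $f$ in a suitable Sobolev space, then $f$ corrects the local solutions to a global one. The condition $f\in L^2$ gives this solution finite mass. To find $f$ we minimize
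$$\|\eta-df\|^2+t\|f\|^2.$$
Pseudoconvexity shows that $\eta-df$ is almost the differential of a pluriharmonic function. The exactness of $\omega^{p-1}$ then forces the minimum to be $O(t)$, and we let $t\to0$.

## §4. The Manifold of Germs.

Put $X_0=X$ if $X$ is compact. Otherwise put $X_0=\{\varrho<c\}$, with $c$ so large that $M\subset X_0$.

Let $\mathcal G$ be the set of pairs $(x,A)$, where $x\in X_0$ and $A$ is a germ at $x$ of a $p$-dimensional complex submanifold. Set $\iota(x,A)=x$. Each $p$-dimensional submanifold $S\subset X_0$ injects into $\mathcal G$ by $x\mapsto(x,S_x)$, and we take these injections as charts. By the identity theorem $\mathcal G$ is Hausdorff. Thus $\mathcal G$ is a complex manifold of dimension $p$, and $\iota$ is a holomorphic immersion.

We give $\mathcal G$ the Kähler metric $\iota^*\omega$, which is in general incomplete. Each component of $\mathcal G$ is second countable, and every function we integrate will vanish outside countably many components. Smooth forms on $X$ are pulled back to $\mathcal G$ without change of notation. They are bounded on $\mathcal G$, because $\overline{X_0}$ is compact.

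For an open set $\Omega\subset\mathcal G$, let $W(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in the norm $(\|u\|^2+\|du\|^2)^{1/2}$, where $\|\cdot\|$ is the $L^2$ norm. Put $W=W(\mathcal G)$. We often use the following fact: if a sequence is bounded in $W$ and converges in $L^2$, then its limit lies in $W$ and the convergence is weak in $W$.

Let $C=\sum n_kV_k$ be a holomorphic $p$-chain in an open set $B\subset X_0$. Its **multiplicity function** on $\iota^{-1}(B)$ is
$$m_C(x,A)=\begin{cases}n_k&\text{if }A\subset V_k,\\0&\text{if $A$ lies in no }V_k.\end{cases}$$
This function is locally constant, by the identity theorem, and it is bounded over compact subsets of $B$. We have $C(\varphi)=\int m_C\,\varphi$, and the integral of $|m_C|$ is the mass of $C$.

**Definition 4.1.** A **patch** is a finite union of sets
$$E(V,K)=\{(x,A):x\in K,\ A\subset V\},$$
where $V$ is a subvariety of pure dimension $p$ in an open set $B\subset X_0$, and $K\subset B$ is compact. A form on a component $N$ of $\mathcal G$ is **tame** if it is square integrable on $N\cap E$ for every patch $E$.

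A patch is closed, has finite volume, and meets only finitely many components of $\mathcal G$. Every compact set lies in a patch. A patch need not be compact, since $V$ may be singular, but the next lemma lets us treat it as if it were.

**Lemma 4.2.** *Let $E$ be a patch.*

(a) *There are locally Lipschitz functions $0\le\kappa_\nu\le1$ on $\mathcal G$ such that $E\cap\operatorname{supp}\kappa_\nu$ is compact, $\operatorname{vol}(E\cap\{\kappa_\nu\ne1\})\to0$, and $\int_E|d\kappa_\nu|^2$ is bounded.*

(b) *If a smooth $(2p-1)$-form $\beta$ vanishes outside $E$, with $\beta\in L^2$ and $d\beta\in L^1$, then $\int d\beta=0$.*

(c) *If a smooth function $u$ vanishes outside $E$, and $u$ and $du$ are bounded, then $u\in W$.*

**Proof.** Write $E=\bigcup E(V_l,K_l)$ and put $\Sigma=\bigcup(K_l\cap\operatorname{Sing}V_l)$. This compact set has finite Hausdorff $(2p-2)$-measure. Cover it by finitely many balls $B(x_a,r_a)$ with $x_a\in\Sigma$, $r_a<1/\nu$ and $\sum r_a^{2p-2}\le C$. By Lelong's monotonicity formula, the part of $E$ over $B(x_a,2r_a)$ has volume at most $Cr_a^{2p}$.

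For each $a$ take a function with values in $[0,1]$ and Lipschitz constant $1/r_a$, equal to $0$ on $B(x_a,r_a)$ and to $1$ outside $B(x_a,2r_a)$. Let $\kappa_\nu$ be the pull-back of their minimum. Since $\iota$ identifies the germs of $V_l$ at regular points with $\operatorname{Reg}V_l$, the set $E\cap\operatorname{supp}\kappa_\nu$ is compact. The two estimates in (a) follow from the volume bound.

For (b), Stokes' theorem gives $\int\kappa_\nu\,d\beta=-\int d\kappa_\nu\wedge\beta$. The right side is at most a constant times the $L^2$ norm of $\beta$ on $E\cap\{\kappa_\nu\neq1\}$, which tends to zero.

For (c), the functions $\kappa_\nu u$ are bounded in $W$ and converge to $u$ in $L^2$. ∎

The same cut-off construction proves the familiar fact that $W(\Omega-Z)=W(\Omega)$ when $Z$ is a nowhere dense analytic subset of $\Omega$.

The next lemma is the reason for admitting all germs into $\mathcal G$.

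**Lemma 4.3.** *Let $P\subset X$ be a coordinate polydisc and let $N'$ be a component of $\iota^{-1}(P)$. There is a nowhere dense analytic subset $Z\subset N'$ such that $N'-Z$ is Stein.*

**Proof.** Order the coordinates on $P=\mathbb D^p\times\mathbb D^{n-p}$ as $(z,w)$, so that $dz_1\wedge\dots\wedge dz_p$ is not identically zero on $N'$. Let $Z$ be its zero set. The points of $N'-Z$ are germs of graphs $w=F(z)$. Germs of such graphs form an open subset of $\iota^{-1}(P)$, and $N'-Z$ is a component of that subset.

Let $\widehat\Omega$ be the component containing $N'-Z$ in the sheaf of germs of holomorphic maps from $\mathbb C^p$ to $\mathbb C^{n-p}$. This is the domain of existence of $F$, an unramified Riemann domain over $\mathbb C^p$. By the theorems of Cartan–Thullen and Oka it is Stein [Ho, §5.4]. Now $N'-Z$ is a component of the subset of $\widehat\Omega$ on which all $|z_j|<1$, all $|F_l|<1$ and, if $X$ is not compact, $\varrho(z,F)<c$. It is therefore pseudoconvex, and hence Stein. ∎

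## §5. The Basic Inequality.

Let $d^c=i(\overline\partial-\partial)$, and let $J$ be the operator on real 1-forms with $J\,du=d^cu$. If a real $(1,1)$-form $a$ on $\mathcal G$ has eigenvalues $a_j$ with respect to $\omega$, put $\operatorname{tr}a=\sum a_j$ and $|a|^2=\sum a_j^2$. The Laplacian is $\Delta u=-d^*du=\operatorname{tr}dd^cu$. For real square integrable forms we have
$$\langle\alpha,\beta\rangle=\frac1{(p-1)!}\int\alpha\wedge J\beta\wedge\omega^{p-1},\tag{5.1}$$
$$Q(a):=\frac1{(p-2)!}\int a\wedge a\wedge\omega^{p-2}=\|\operatorname{tr}a\|^2-\|a\|^2.\tag{5.2}$$
If $\alpha$ is a closed real 1-form, then $dJ\alpha$ is a real $(1,1)$-form with trace $-d^*\alpha$. If $\chi$ is a smooth function on $X$, then $\Delta\chi=\operatorname{tr}dd^c\chi$ is bounded on $\mathcal G$.

**Proposition 5.1.** *Let $u\in W$ be smooth and real, with $\Delta u\in L^2$. Then $dd^cu\in L^2$ and $Q(dd^cu)\ge0$.*

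**Proof.** *Step 1. The assertion holds on any Stein open set $\Omega\subset\mathcal G$, for $u\in W(\Omega)$.*

Exhaust $\Omega$ by relatively compact, smoothly bounded, pseudoconvex open sets $\Omega_j$. Let $u_j$ be the orthogonal projection of $u$ onto $W(\Omega_j)$. Then $u_j\to u$ in $W(\Omega)$, and
$$\Delta u_j-u_j=\Delta u-u\quad\text{on }\Omega_j.$$
By elliptic regularity $u_j$ is smooth on $\overline{\Omega_j}$ and vanishes on the boundary. Near the boundary write $u_j=v\rho$, where $\rho$ is a defining function of $\Omega_j$. Stokes' theorem and pseudoconvexity give
$$\int_{\Omega_j}(dd^cu_j)^2\wedge\omega^{p-2}=\int_{\partial\Omega_j}v^2\,d^c\rho\wedge dd^c\rho\wedge\omega^{p-2}\ge0.$$
By (5.2),
$$\|dd^cu_j\|_{\Omega_j}\le\|\Delta u_j\|_{\Omega_j}\le\|\Delta u\|+\|u-u_j\|.$$
Weak lower semicontinuity on compact sets now gives $\|dd^cu\|\le\|\Delta u\|$, which is the assertion.

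*Step 2. Localization.* Choose finitely many real smooth functions $\zeta_k$ on $X$, compactly supported in coordinate polydiscs $P_k$, with $\sum\zeta_k^2=1$ on $X_0$. Then $\zeta_ku\in W(\iota^{-1}P_k)$ and $\Delta(\zeta_ku)\in L^2$. On each component $N'$ of $\iota^{-1}P_k$ we have $W(N')=W(N'-Z)$, with $Z$ as in Lemma 4.3, so Step 1 applies. Summing over the components, we get
$$dd^c(\zeta_ku)\in L^2\quad\text{and}\quad Q(dd^c(\zeta_ku))\ge0.\tag{5.3}$$
We have
$$dd^c(\zeta_ku)=\zeta_k\,dd^cu+b_k+u\,dd^c\zeta_k,\qquad b_k=d\zeta_k\wedge d^cu+du\wedge d^c\zeta_k.\tag{5.4}$$
The last two terms are in $L^2$. Hence $\zeta_k\,dd^cu\in L^2$ for all $k$, and so $dd^cu\in L^2$.

*Step 3. The localization creates no error.* Put
$$\sigma=\sum d\zeta_k\wedge d^c\zeta_k,\qquad\mu=\sum d^c\zeta_k\wedge dd^c\zeta_k.$$
From $\sum\zeta_k^2=1$ we get $\sum\zeta_kb_k=0$ and $\sum\zeta_k\,dd^c\zeta_k=-\sigma$. Also
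$$\sum b_k^2=-2\sigma\wedge du\wedge d^cu,\qquad d\sigma=-\sum d\zeta_k\wedge dd^c\zeta_k.$$
Squaring (5.4) and summing gives
$$\begin{aligned}\sum_k\big(dd^c(\zeta_ku)\big)^2-(dd^cu)^2&=-\sigma\wedge dd^c(u^2)-d\sigma\wedge d^c(u^2)+d(u^2)\wedge\mu+u^2d\mu\\&=d(u\beta),\end{aligned}$$
where $\beta=u\mu-2\sigma\wedge d^cu$. Both $\beta$ and $d\beta$ are in $L^2$. The identity $\int d(\phi\beta)\wedge\omega^{p-2}=0$ holds for $\phi\in C_c^\infty$, and so by density for $\phi=u$. Therefore
$$Q(dd^cu)=\sum_k Q(dd^c(\zeta_ku)),$$
and this is non-negative by (5.3). ∎

## §6. The One-Form Dual to a Boundary.

**Definition 6.1.** A **dual pair** for $M$, carried by a patch $E$, consists of a real integrable function $g$ and a smooth, real, closed 1-form $\eta$ on $\mathcal G$ with the following properties.

(i) The form $\eta$ vanishes outside $E$, and $\eta$ and $dJ\eta$ are bounded.

(ii) The function $e^{2\pi ig}$ agrees almost everywhere with a smooth function $\Phi$, which equals $1$ outside $E$ and satisfies $d\Phi=2\pi i\,\Phi\eta$.

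(iii) For every smooth $(2p-1)$-form $\varphi$ on $X$,
$$\int g\,d\varphi=\int_M\varphi-\int\eta\wedge\varphi.$$

**Proposition 6.2.** *If $M$ bounds locally, then it has a dual pair. The patch $E$ can be chosen so that $\iota(E)$ lies in a compact subset of any given neighborhood of $M$.*

**Proof.** Cover $M$ by open sets $B_1,\dots,B_r\subset X_0$, lying in the given neighborhood, on which there are local solutions $T_1,\dots,T_r$. Put $B_0=X-M$ and $T_0=0$. Let $\{\chi_i\}$ be a subordinate partition of unity, with supports $K_i$ which are compact for $i\ge1$.

The multiplicity function $m_i$ of $T_i$ is integrable. It is defined almost everywhere on $\iota^{-1}(B_i)$, since $\iota^{-1}(M)$ has measure zero. By Theorem 2.2 the closed current $T_i-T_j$ is a holomorphic chain in $B_i\cap B_j$. Its multiplicity function $m_{ij}$ is locally constant, and equals $m_i-m_j$ almost everywhere. Define
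$$g=\sum_i\chi_im_i,\qquad E=\bigcup_{i\ne j}\{m_{ij}\neq0\}\cap\iota^{-1}(K_i\cap K_j).$$
Then $E$ is a patch. On $\iota^{-1}(B_j)$ we have $g=m_j+g_j$, where $g_j=\sum_i\chi_im_{ij}$ is smooth. The differences $g_j-g_k$ are locally constant integers. Hence $\eta=dg_j$ and $\Phi=e^{2\pi ig_j}$ are globally defined.

Given $y\in\mathcal G$, choose $j$ with $\iota(y)\in K_j$. If $y\notin E$, then $g_j$ vanishes near $y$. In any case we have at $y$
$$\eta=\sum_i m_{ij}\,d\chi_i,\qquad dJ\eta=\sum_i m_{ij}\,dd^c\chi_i,$$
and $m_{ij}$ is bounded over $K_i\cap K_j$. This proves (i) and (ii).

Since $\sum d\chi_i=0$, we also have $\eta=\sum m_i\,d\chi_i$ almost everywhere. As $\chi_0$ vanishes near $M$,
$$\int g\,d\varphi=\sum_iT_i\big(d(\chi_i\varphi)\big)-\sum_iT_i(d\chi_i\wedge\varphi)=\int_M\varphi-\int\eta\wedge\varphi.\qquad∎$$

## §7. From Local to Global.

Fix a dual pair $(g,\eta)$ carried by $E$. For $t>0$ put
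$$\mathcal E(t)=\min_{f\in W}\ \big(\|\eta-df\|^2+t\|f\|^2\big).$$
Let $f_t$ be the unique minimizer, and put $\alpha_t=\eta-df_t$. The Euler equation is
$$\langle\alpha_t,d\phi\rangle=t\langle f_t,\phi\rangle\quad\text{for all }\phi\in W.\tag{7.1}$$
Thus $d^*\alpha_t=tf_t$, and $f_t$ is smooth. It vanishes on the components of $\mathcal G$ which miss $E$. Taking $\phi=f_t$ in (7.1) gives
$$\mathcal E(t)=\langle\eta,\alpha_t\rangle.\tag{7.2}$$

**Lemma 7.1.** $\ \|dJ\alpha_t\|^2\le t\,\mathcal E(t)$.

**Proof.** The function $d^*\eta=-\operatorname{tr}dJ\eta$ is bounded and supported in $E$. So $\Delta f_t=tf_t-d^*\eta$ is in $L^2$, and Proposition 5.1 applies to $f_t$. Since $dJ\alpha_t=dJ\eta-dd^cf_t$,
$$Q(dJ\alpha_t)=Q(dd^cf_t)+\frac1{(p-2)!}\int d\Big(J\eta\wedge(dJ\eta-2dd^cf_t)\wedge\omega^{p-2}\Big).$$
The integral is zero by Lemma 4.2(b), so $Q(dJ\alpha_t)\ge0$. By (5.2),
$$\|dJ\alpha_t\|^2\le\|d^*\alpha_t\|^2=t^2\|f_t\|^2\le t\,\mathcal E(t).\qquad∎$$

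**Proposition 7.2.** *If $\liminf_{t\to0}\mathcal E(t)/t<\infty$, then $M$ bounds.*

**Proof.** Along a sequence $t\to0$, the functions $f_t$ are bounded in $L^2$ and $df_t\to\eta$ in $L^2$. A weak limit $f\in W$ satisfies $df=\eta$. It is smooth, and it vanishes on the components which miss $E$.

We first arrange that $g-f$ is integer valued. By (ii), the function $c=\Phi e^{-2\pi if}$ is locally constant, and $c=1$ on the components which miss $E$. On each of the finitely many other components,
$$c-1=(\Phi-1)-c\,(e^{2\pi if}-1).$$
The real and imaginary parts of the right side belong to $W$. For the first term this is Lemma 4.2(c). The second is a Lipschitz function of $f$ which vanishes at $0$. So if $c\neq1$ on a component, then the constant functions on that component belong to $W$, and we may add a constant to $f$ there to make $c=1$.

Now $m=g-f$ is integer valued almost everywhere. Outside $E$ the function $f$ is integer valued and square integrable. Hence the set $\{f\neq0\}$ has finite volume, and $f$ and $m$ are integrable. Define a current on $X$ by
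$$T(\psi)=\int_{\mathcal G}m\,\psi.$$
It is a mass-convergent sum of integer multiples of measurable pieces of complex submanifolds. So it is rectifiable and of bidimension $(p,p)$, with finite mass and support in $\overline{X_0}$.

To compute $dT$, choose $\phi_\nu\in C_c^\infty(\mathcal G)$ converging to $f$ in $W$, and put
$$f^\nu=\max\big(-|f|,\min(\phi_\nu,|f|)\big).$$
These are Lipschitz functions with compact support which converge weakly to $f$ in $W$. They vanish outside $\{f\neq0\}$, and so, almost everywhere, do their differentials. Every smooth form $\varphi$ on $X$ is square integrable on $\{f\ne0\}$. We may therefore pass to the limit in $\int f^\nu d\varphi=-\int df^\nu\wedge\varphi$, and we get
$$\int f\,d\varphi=-\int\eta\wedge\varphi.$$
Subtracting this from (iii) gives $dT=M$. By Theorem 2.2, $T$ is a holomorphic chain in $X-M$. ∎

**Proof of Theorem 3.1.** Since $M$ is a deformation retract of a neighborhood, there is a smooth form $\lambda$ near $M$ with $d\lambda=\omega^{p-1}$. By Proposition 6.2 we can choose a dual pair for which $\lambda$ is defined and bounded on $E$. Apply Lemma 4.2(b) to the form $\eta\wedge J\alpha_t\wedge\lambda$. With (7.2), (5.1) and Lemma 7.1 this gives
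$$(p-1)!\,\mathcal E(t)=\int\eta\wedge J\alpha_t\wedge d\lambda=\int\eta\wedge dJ\alpha_t\wedge\lambda\le C\|dJ\alpha_t\|\le C\sqrt{t\,\mathcal E(t)},$$
where $C$ does not depend on $t$. Hence $\mathcal E(t)/t$ is bounded, and Proposition 7.2 applies. ∎

## §8. Local Solutions.

Corollaries 3.2 and 3.3 follow from Theorem 3.1 and the next proposition. Its ingredients are known. The propagation step is a case of results in [HT], [J] and [Me], and we include a direct argument.

**Proposition 8.1.** *A maximally complex $M$ bounds locally if it is real analytic, or if it is of class $C^2$ and globally minimal.*

**Proof.** Given $x\in M$, choose coordinates centered at $x$ with $T_xM\subset\mathbb C^p\times0$. Near $x$, $M$ is the graph of a CR map $F$ over a real hypersurface $M_0\subset\mathbb C^p$. In the real analytic case $F$ extends holomorphically to a neighborhood of $0$, and one half of the graph of the extension is a local solution.

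Now let $M$ be of class $C^2$. Call a point of $M$ *good* if near it $M$ is the boundary of a complex $p$-manifold which is $C^1$ up to the boundary. The good points form an open set, and each has a local solution. In our coordinates, a point is good exactly when $F$ extends holomorphically to one side of $M_0$ there, and the extension is $C^1$ up to $M_0$.

We use two theorems.

- *The jump formula* [C]. Near $0$ we can write $F=F^+-F^-$, where $F^\pm$ are holomorphic on the two sides $\Omega^\pm$ of $M_0$ and are $C^1$ up to $M_0$. It follows that a point is good exactly when one of $F^\pm$ continues holomorphically across it.
- *Trépreau's theorem* [T]. If $M_0$ contains no germ of complex hypersurface through $0$, then for one of its two sides every holomorphic function on that side continues across $0$.

Suppose $x$ is not good. Then $M_0$ contains a complex hypersurface $H$ through $0$. We claim that no point of $H$ near $0$ is good.

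Choose coordinates $(z',z_p)$ with $H=\{z_p=0\}$ and $T_0M_0=\{\operatorname{Im}z_p=0\}$. On a small polydisc, with $|z'|<r$, the hypersurface $M_0$ is a graph $\operatorname{Im}z_p=\phi(z',\operatorname{Re}z_p)$ of small slope, and $\phi(z',0)=0$. Suppose that a point $(y',0)$ with $|y'|<r$ is good. By symmetry we may assume that $F^-$ continues across it and that $\Omega^-$ lies below the graph.

For small $\epsilon>0$ the set $\{|z'|<r,\ |z_p+i\epsilon|<\epsilon/2\}$ lies in $\Omega^-$. Expand
$$F^-=\sum_k a_k(z')(z_p+i\epsilon)^k.$$
Then $|a_k|\le C(\epsilon/2)^{-k}$ for $|z'|<r$. Moreover $|a_k|\le Cb^{-k}$ on a fixed small ball about $y'$, with $b>0$ independent of $\epsilon$. By the two-constants theorem there is a $\delta>0$, independent of $\epsilon$, such that the radius of convergence is at least $b^\delta(\epsilon/2)^{1-\delta}$ for $z'$ near $0$. For small $\epsilon$ this exceeds $2\epsilon$. So $F^-$ continues across $0$, a contradiction.

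The graph of $F$ over $H$ is a complex manifold. The points which are not good therefore form a compact union of $(p-1)$-dimensional complex manifolds. By global minimality this set is empty. ∎

## §9. A Linear Moment Condition.

We now prove Theorem 3.4, so $X$ is compact and $M$ is connected and real analytic. By §8, at each $x\in M$ there is a unique germ $S_x$ of $p$-dimensional complex manifold containing $M$. The map $x\mapsto(x,S_x)$ embeds $M$ as a real hypersurface in $\mathcal G$. The maximal continuation $N$ is the component of $\mathcal G$ which contains it.

Choose a relatively compact tubular neighborhood $U=M\times(-2,2)\subset N$, with second coordinate $s$, such that $M$ is oriented as the boundary of $\{s<0\}$. Let $\tau=\tau(s)$ be smooth and non-decreasing, equal to $0$ for $s\le-1$ and to $1$ for $s\ge1$. Put
$$\eta=d\tau,\qquad g=\tau-\mathbf 1_{\{s>0\}}$$
on $U$, and extend both by zero. By Stokes' theorem $(g,\eta)$ is a dual pair, and
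$$\int\eta\wedge\beta=\int_M\beta\quad\text{for every closed $(2p-1)$-form $\beta$ on }U.\tag{9.1}$$

**Necessity.** Suppose $dT=M$. On a small neighborhood $B$ of $x\in M$, represent $S_x$ by a closed submanifold $S$, and put $S^-=S\cap\{s<0\}$. By Theorem 2.2, $T-S^-$ is a holomorphic chain in $B$. So on $\iota^{-1}(B)$ the function $m_T$ differs almost everywhere from $\mathbf 1_{S^-}$ by a locally constant function.

It follows that $f=g-m_T$ agrees almost everywhere with a smooth function on $\mathcal G$, and that $df=\eta$. Since $X$ is compact, $f$ is bounded and vanishes outside a patch. If $\theta$ is a tame closed 1-form on $N$, then Lemma 4.2(b) applies to $f\theta\wedge\omega^{p-1}$. Together with (9.1) it gives (3.1).

**Sufficiency.** Suppose that $M$ does not bound. By Proposition 7.2, $\mathcal E(t)/t\to\infty$ as $t\to0$. The closed forms $\widehat\alpha_t=\alpha_t/\mathcal E(t)$ are exact on $U$. By (7.2) and Lemma 7.1 they satisfy
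$$\langle\eta,\widehat\alpha_t\rangle=1,\qquad\|dJ\widehat\alpha_t\|^2\le t/\mathcal E(t)\to0.\tag{9.2}$$
It is enough to show that a subsequence converges weakly in $L^2_{\rm loc}(N)$ to a tame form $\alpha$. Indeed, we then have $d\alpha=dJ\alpha=0$, so $\theta=\frac12(\alpha+iJ\alpha)$ is a tame closed holomorphic 1-form. On $U$ we have $\alpha=dh$ with $h$ pluriharmonic, and $\theta=\partial h$. By (5.1), (9.1) and (9.2),
$$\int_M\theta\wedge\omega^{p-1}=\tfrac i2\,(p-1)!\neq0.$$

The function $\mathcal E$ is non-decreasing. If its limit at $0$ is positive, then $\|\widehat\alpha_t\|^2\le1/\mathcal E(t)$ is bounded. A weak limit is then square integrable on all of $N$, and we are done. So assume that $\mathcal E(t)\to0$.

Now $\eta=\lim df_t$ in $L^2$, so $\eta$ is exact on $N$. Thus $\tau$ extends to a function on $N$ with $d\tau=\eta$, taking only the values $0$ and $1$ outside $U$. Put
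$$h_t=\tau-f_t,\qquad v_t=h_t/\mathcal E(t),$$
so that $dh_t=\alpha_t$ and $dv_t=\widehat\alpha_t$.

*Step 1. For small $t$ we have $0\le h_t\le1$, $|\Delta v_t|\le1$, and*
$$\int_{\{a<v_t<b\}}|dv_t|^2\le2(b-a)\quad\text{for all }a<b.\tag{9.3}$$

Let $G(x)=\min(\max(x,a),b)$, and put $\phi=G(\tau)-G(h_t)$. Approximating $f_t$ by functions of compact support shows that $\phi\in W$.

First take $a=0$ and $b=1$. Then $|\phi|\le|f_t|$ and $|\eta-d\phi|\le|\alpha_t|$, so $\phi=f_t$ by uniqueness of the minimizer. Hence $0\le h_t\le1$ and $|f_t|\le1$. It follows that $|\Delta v_t|=t|f_t|/\mathcal E(t)\le1$ for small $t$.

For general $a<b$ we have $f_t\phi\ge0$, so (7.1) gives
$$\int_{\{a<h_t<b\}}|dh_t|^2\le\langle\alpha_t,dG(\tau)\rangle.$$
Write $G(\tau)=G(0)+k\tau+r$, where $k=G(1)-G(0)\le b-a$. The function $r$ has compact support in $U$, and $|r|\le k$. By (7.1) and (7.2),
$$\langle\alpha_t,dG(\tau)\rangle=k\,\mathcal E(t)+t\langle f_t,r\rangle\le k\big(\mathcal E(t)+t\operatorname{vol}U\big)\le2(b-a)\,\mathcal E(t)$$
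for small $t$. Rescaling gives (9.3).

*Step 2. Convergence.* Let $D\subset\subset N$ be a connected, smoothly bounded domain, and let $c_t$ be a median of $v_t$ on $D$. For $k>0$, each of the functions $\min((v_t-c_t)^\pm,k)$ vanishes on at least half of $D$. By (9.3) its Dirichlet integral is at most $2k$. The Sobolev–Poincaré inequality, with exponent $2p/(p-1)$, gives
$$\operatorname{vol}\{y\in D:|v_t(y)-c_t|\ge k\}\le C_D\,k^{-p/(p-1)}.$$
So $v_t-c_t$ is bounded in $L^1(D)$. Since $|\Delta v_t|\le1$, interior elliptic estimates bound $dv_t$ in $C^{1/2}$ on compact subsets of $D$.

Fix $y_0\in N$. Along a subsequence, $v_t-v_t(y_0)$ converges in $C^1_{\rm loc}(N)$ to a function $h$. By (9.2), $h$ is pluriharmonic. Put $\alpha=dh$.

*Step 3. The form $\alpha$ is tame.* Let $V$ be an irreducible $p$-dimensional subvariety of an open set in $X$, with $\operatorname{Reg}V\subset N$, and let $x\in V$. We must show that $dh$ is square integrable on $V$ near $x$.

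Represent a neighborhood of $x$ in $V$ as a finite branched covering $\pi$ of a neighborhood of $\overline{\mathbb D}{}^{p-1}\times\overline{\mathbb D}$. We can arrange that the covering is unbranched over $\overline{\mathbb D}{}^{p-1}\times\partial\mathbb D$. The preimage $K$ of this last set is a compact subset of $\operatorname{Reg}V$. Each curve $C_{z'}=\pi^{-1}(\{z'\}\times\overline{\mathbb D})$ has its boundary in $K$, and lies in $\operatorname{Reg}V$ except for finitely many points.

By (9.2), $dd^cv_t\to0$ in $L^1$ on this piece of $V$. By Fubini's theorem there is a further subsequence along which, for almost every $z'$, the total variation of $dd^cv_t$ on $C_{z'}$ tends to zero.

Fix such a $z'$. Each $v_t$ is bounded, so its Laplacian on the normalization of $C_{z'}$ has no point masses. Therefore $v_t$ is the sum of the Poisson integral of its boundary values and a Green potential, and these potentials tend to zero in $L^1$. In the limit we get $|h|\le\max_K|h|$ on $C_{z'}$. By continuity, $h$ is bounded on $\operatorname{Reg}V$ near $x$.

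Let $\chi$ be a cut-off function on $X$, supported near $x$ and equal to $1$ on a smaller neighborhood. Let $\kappa_\nu$ be given by Lemma 4.2(a) for the patch $E(V,\operatorname{supp}\chi)$. Since $h$ is harmonic, Caccioppoli's inequality gives
$$\int_V\chi^2\kappa_\nu^2|dh|^2\le4\int_Vh^2|d(\chi\kappa_\nu)|^2\le C.$$
Letting $\nu\to\infty$ completes the proof of Theorem 3.4. ∎

## §10. A Boundary without Local Solutions.

We prove Theorem 3.5. Let $\Gamma$ be a torsion-free cocompact group of automorphisms of $\mathbb D$, and put $\Sigma=\mathbb D/\Gamma$. Let $\Gamma$ act diagonally on pairs $(z,\xi)$, and set
$$M_0=(\mathbb D\times S^1)/\Gamma\ \subset\ R=(\mathbb D\times\mathbb P^1)/\Gamma.$$
Then $M_0$ is a Levi-flat hypersurface in the projective ruled surface $R$. Let $L\to R$ be the pull-back of $K_\Sigma^{\ell}$, with $\ell=2k+3$, and let $X=\mathbb P(L\oplus\mathcal O)$.

Let $\mathcal B$ be the Banach space of CR sections of $L|_{M_0}$ of class $C^k$. For $s\in\mathcal B$, the graph $M_s\subset X$ is maximally complex, and it is isotopic to the zero section over $M_0$.

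The topological sections $\xi=z$ and $\xi=1/\bar z$ of $R\to\Sigma$ are disjoint from each other and from $M_0$. Their self-intersection numbers are $\pm\chi(\Sigma)\neq0$. Since $b_2(R)=2$, their dual classes span $H^2(R;\mathbb R)$. So this group restricts to zero on $M_0$, and every Kähler form on $X$ is exact on every $M_s$.

Suppose $M_s$ bounds. By the boundary regularity theorem ([HL₁], [H]; see [HL₃, §2]), near almost every point $M_s$ is the boundary of a complex manifold which is $C^1$ up to the boundary. Then $s$ extends holomorphically to one side of $M_0$ near some point. We shall find an $s$ for which this happens nowhere.

Take a countable dense set of points $z_0\in\mathbb D$. Take also a countable family of small discs $D$, with boundaries orthogonal to $S^1$, such that the arcs $D\cap S^1$ form a base for the topology of $S^1$. Let $D'$ be either component of $D-S^1$, and let $b\in\mathbb N$. Consider the set of $s\in\mathcal B$ such that $s(z_0,\cdot)$ is, on $D\cap S^1$, the boundary value of a holomorphic function on $D'$ bounded by $b$. This set is closed, convex and symmetric. By Baire's theorem it suffices to show that it has no interior.

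If it had an interior point, then every $s\in\mathcal B$ would have such an extension to $D'$, bounded by $C\|s\|_{C^k}$. Suppose $D'$ is the outer component. For the inner one, replace $j$ by $-j$ below. For $j\ge1$ consider the Poincaré series
$$s_j(z,\xi)=\sum_{\gamma\in\Gamma}\gamma'(z)^{\ell}\,(\gamma\xi)^j.$$
Put $\epsilon_\gamma=1-|\gamma^{-1}(0)|$, so that $\sum\epsilon_\gamma^2<\infty$. We have $|\gamma'(z)|\le C\epsilon_\gamma$ locally uniformly in $z$. On $S^1$ the $i$-th derivative of $(\gamma\xi)^j$ is $O((j/\epsilon_\gamma)^i)$. Hence $s_j\in\mathcal B$ and $\|s_j\|_{C^k}\le Cj^k$.

The series also converges for $|\xi|\le1$, with a bound independent of $j$. For $|\xi|\le\rho<1$ we have $|\gamma\xi|\le1-c_\rho\epsilon_\gamma$, and so
$$|s_j(z_0,\xi)|\le C\sum_\gamma\epsilon_\gamma^{\ell}\,e^{-c_\rho j\epsilon_\gamma}\le C_\rho\, j^{2-\ell}.$$
Together with the assumed extension to $D'$, this makes $s_j(z_0,\cdot)$ holomorphic on $D$ and bounded there by $Cj^k$.

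Fix a compact arc $I\subset D\cap S^1$. By symmetry, the inner half of $\partial D$ has harmonic measure $1/2$ at each point of $I$. So for $\rho$ near $1$, the set $\partial D\cap\{|\xi|\le\rho\}$ has harmonic measure at least $1/3$ there. The two-constants theorem gives
$$|s_j(z_0,\xi)|\le Cj^{(2-\ell)/3+2k/3}=Cj^{-1/3}\quad\text{on }I.$$

On the other hand, for $\gamma\ne1$ the map $\xi\mapsto\gamma\xi/\xi$ of $S^1$ to itself is real analytic and non-constant. By the Riemann–Lebesgue lemma and dominated convergence,
$$\int_Is_j(z_0,\xi)\,\xi^{-j}\,|d\xi|\longrightarrow\operatorname{length}(I)>0.$$
This contradiction proves Theorem 3.5. ∎

## §11. The Relation to Earlier Work.

The criteria of [DH] and [HL₃] also cover real curves, and boundaries of low regularity with no local hypothesis, so they are not contained in our results. They are confined to projective manifolds, and they ask for auxiliary functions or polynomials satisfying non-linear equations. For $p\ge2$, Corollary 3.2 replaces this search by a computation in the homology of $M$, and Theorem 3.4 shows that for connected real analytic $M$ the obstruction is linear in general.

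In Kähler manifolds, Ivashkovich [I] solved the problem for strictly pseudoconvex $M$ which have dimension at least five, or which already bound an abstract Stein domain. Sarkis [S] treated boundaries in products $U\times X$ by studying their slices. The results above need neither pseudoconvexity nor a fibration.

Several ideas in the proof come from elsewhere.

- The integration by parts in Step 1 of Proposition 5.1 goes back to Grauert and Riemenschneider [GR]. It is the complex counterpart of the classical Hessian estimate on convex domains.
- The resulting pluriharmonicity of harmonic functions underlies the work of Napier and Ramachandran on ends and on the Bochner–Hartogs phenomenon [NR]. Theorem 3.4 is in the spirit of their dichotomy.
- The use of $\omega^{p-1}$ in §7 is a form of the $L^2$ Lefschetz theorem, which Gromov [G] exploited on complete manifolds.
- Removing an analytic set in order to reach a Stein manifold is a device of $L^2$ theory; see Demailly [De].
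- Embeddings of Levi-flat manifolds with finite smoothness were constructed by Ghys [Gh], using Poincaré series, and by Ohsawa and Sibony [OS].

The new point is that these methods can be made to work on the manifold of germs, which is incomplete and has no bounded geometry and no evident exhaustion. There they produce a subvariety of finite volume.

Two questions remain open here. First, we do not know whether Corollary 3.2 holds for every $M$ of class $C^\infty$. The examples of §10 have only finite smoothness, and Adachi's results [Ad] suggest that this may be unavoidable. Second, it is natural to expect that a real analytic $M$ which does not bound differs by the boundary of a holomorphic chain from a compact level set of a pluriharmonic function. Theorem 3.4 produces such a function, but we have not proved that it has a compact level set.
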